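# Instability of solitary waves in the nonlinear Dirac equation with subquintic nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonlinear Dirac equation in 1+1 dimensions with the scalar-scalar nonlinearity $|\bar\Psi\Psi|^\kappa\Psi$. For $0<\kappa<2$, simulations have indicated that the solitary waves $\psi_\omega(x)e^{-i\omega t}$ are stable on intervals of frequencies reaching the non-relativistic limit. We prove that for every $0<\kappa<2$ with $\kappa\ne1$, every solitary wave, with one hump or two, is orbitally unstable in each Sobolev space $H^s$, $0<s\le1$. This includes the energy space $H^{1/2}$. Arbitrarily small perturbations lead to arbitrarily large norms. For $1<\kappa<2$ we construct exact self-accelerating solutions of arbitrarily small charge, made of two pulses of negative energy and one of positive energy. They also show that the vacuum is unstable and that generic $H^1$ solutions are unbounded. For $0<\kappa<1$ the growth occurs in the tail of the wave, in an arbitrarily short time. No spectral assumption or numerical input is used.

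## I. Introduction

The nonlinear Dirac (NLD) equation with scalar self-interaction [1] has explicit solitary waves in 1+1 dimensions for every exponent $\kappa>0$ and every frequency $0<\omega<m$ [2]. Its energy is unbounded in both directions, so the variational proofs of stability for the nonlinear Schrödinger (NLS) equation do not carry over.

Shao, Quintero, Mertens, Cooper, Khare and Saxena [3] showed that three standard stability criteria contradict each other for the NLD equation, and turned to simulations. For each $\kappa<2$ that they tested they found a set of stable frequencies, for example $[0.47,1)$ at $\kappa=1/2$ and $[0.59,0.64]\cup[0.85,1)$ at $\kappa=3/2$, with $m=1$. All two-hump waves appeared unstable. Some of the observed instabilities were later attributed to the numerical method [4,5].

The rigorous results obtained since then mostly concern the linearized equation. For $\omega$ near $m$, the waves are linearly unstable if $\kappa>2$ [6], and spectrally stable if $1<\kappa\le2$ [7] or $\kappa=1$ [8]. Eigenvalue bounds away from this limit are given in [9]. At the nonlinear level, Comech, Phan and Stefanov [4] proved asymptotic stability in $H^1$ for quintic and higher nonlinearities, for perturbations of one parity and under spectral assumptions checked numerically. To our knowledge, orbital stability has not been decided for any of these waves with non-integer $\kappa<2$.

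We decide it here for all of them, and the answer is negative. This holds even in the non-relativistic regime, where the limiting NLS soliton is orbitally stable.

Several known ideas enter the proof. Bondi [10] observed that bodies with masses of opposite signs can accelerate together. Soliton versions of this effect have been studied numerically and variationally for coupled NLS equations [11,12], and accelerating solutions of the free Dirac equation appear in [13]. We use the $SU(1,1)$ symmetry of the model [14], and we treat the space coordinate as the evolution variable, as in [15]. The passage from instability to generic unboundedness follows Hani [16]. The main new step is an exact accelerating solution of the full NLD equation, whose radiation is weak enough for it to reach any prescribed rapidity.

In Section II we recall the solitary waves and state the theorem. In Section III we pass to an accelerated frame and take the non-relativistic limit. Section IV constructs the self-accelerating solution. In Section V we prove the theorem in the two ranges of $\kappa$ and discuss its scope. Section VI is a summary.

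## II. Review of exact solutions and statement of the result

We scale the mass and the coupling to 1 and take $\gamma^0=\sigma_3$, $\gamma^1=i\sigma_2$, as in [3]. A non-integer power of $S=\bar\Psi\Psi$ is understood as $|S|^\kappa$, as in [6]. The equation is
$$\partial_t\Psi+\sigma_1\partial_x\Psi=-i(1-|S|^\kappa)\sigma_3\Psi .\tag{1}$$
In terms of $\Psi_\pm=(\Psi_1\pm\Psi_2)/\sqrt2$ it reads
$$(\partial_t\pm\partial_x)\Psi_\pm=-i(1-|S|^\kappa)\Psi_\mp,\qquad S=2\,\mathrm{Re}(\Psi_+^*\Psi_-).\tag{2}$$
For $0<\omega<1$ and $\beta=\sqrt{1-\omega^2}$, the solitary wave $\psi_\omega=(u,iv)^T$ is given by $u>0$ and
$$S_\omega^\kappa=(u^2-v^2)^\kappa=\frac{(\kappa+1)\beta^2}{1+\omega\cosh2\kappa\beta x},\qquad \frac vu=\sqrt{\frac{1-\omega}{1+\omega}}\tanh\kappa\beta x .$$
Hence $S_\omega\asymp|\psi_\omega|^2\asymp e^{-2\beta|x|}$ and $|\psi_\omega'|\le C|\psi_\omega|$. Here $\asymp$ means that the ratio lies between two positive constants.

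The wave is *orbitally stable in $H^s$* if solutions starting sufficiently near $\psi_\omega$ in $H^s$ stay, for all $t\ge0$, in a prescribed neighborhood of its translates and phase rotations.

**Theorem.** *Let $0<\kappa<2$, $\kappa\ne1$, $0<\omega<1$ and $0<s\le1$. For all $\delta,R>0$ there are $T>0$ and a solution $\Psi\in C([0,T];H^1)$ of Eq. (1) with*
$$\|\Psi(0)-\psi_\omega\|_{H^s}<\delta,\qquad \|\Psi(T)\|_{H^s}>R.\tag{3}$$
*Its initial datum is smooth, and it is the only continuous solution with that datum. In particular, $\psi_\omega$ is orbitally unstable in $H^s$. Moreover:*

*(a) If $1<\kappa<2$, the first inequality can be required in $H^1$, and $\psi_\omega$ can be replaced by any $H^1$ datum whose solution is global, including $0$. The data whose maximal solutions are unbounded in $H^1$ form a dense $G_\delta$ subset of $H^1$.*

*(b) If $0<\kappa<1$, then $T$ can be any sufficiently small positive number, independently of $\delta$ and $R$.*

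We need three general facts.

First, for $a>0$ the $SU(1,1)$ transformation
$$B_a:\quad\Psi_+\mapsto a\,\mathrm{Re}\,\Psi_++\tfrac ia\,\mathrm{Im}\,\Psi_+,\qquad \Psi_-\mapsto\tfrac1a\,\mathrm{Re}\,\Psi_-+ia\,\mathrm{Im}\,\Psi_-$$
preserves $S$ and Eq. (2). For $a\ge1$, in every $H^s$ norm,
$$\|B_a\Psi\|\le a\|\Psi\|,\qquad\|B_a\Psi\|^2+\|B_a(i\Psi)\|^2\ge a^2\|\Psi\|^2.\tag{4}$$

Second, Plancherel's theorem gives
$$\|\Psi(\cdot+l)-\Psi\|_{L^2}\le2\,l^s\|\Psi\|_{H^s}.\tag{5}$$

Third, for $\kappa>1$ the map $\Psi\mapsto|S|^\kappa\Psi$ is continuous on $H^1$, with norm at most $C\|\Psi\|_\infty^{2\kappa}\|\Psi\|_{H^1}$. It is Lipschitz in $L^2$ on bounded subsets of $L^\infty$. Contraction in the $L^2$ metric on a ball of $H^1$ [17] therefore gives the usual Cauchy theory:

- A unique $H^1$ solution exists as long as its supremum norm stays bounded.
- Suppose it exists on $[0,T]$. Data that are bounded in $H^1$ and converge to its datum in $L^2$ eventually have solutions on $[0,T]$, and these converge in $L^2\cap L^\infty$. In particular, $\|\Psi(T)\|_{H^s}$ is lower semicontinuous in the datum.
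- By integration of Eq. (2) along characteristics, a continuous solution is determined by its data in their domain of dependence.

## III. The accelerated frame and its non-relativistic limit

In Sections III and IV we assume $1<\kappa<2$. The small parameter is $\varepsilon$, and we put
$$\eta=e^{-1/\sqrt\varepsilon},\qquad L=\frac3{\sqrt\varepsilon},\qquad\rho_0=\frac2{\varepsilon\eta^3},\qquad A=\Big(\frac{\eta^2}2\Big)^{1/(2\kappa)}.$$
Every positive power of $\eta$ is negligible compared with every power of $\varepsilon$. Constants never depend on $\varepsilon$.

### A. Equations for the harmonics

We use Rindler coordinates $x=\rho\cosh\theta$, $t=\rho\sinh\theta$, and set
$$\tau=\rho_0\theta,\qquad y=\eta(\rho_0-\rho),\qquad\lambda=\rho_0/\rho=(1-\varepsilon\eta^2y/2)^{-1}.$$
The coordinate $y$ increases from the front of the accelerating object toward the horizon behind it. Let $b_0=2^{\kappa/(2-\kappa)}>2$ and fix $2<b_-<b_0<b_+$. For $b\in[b_-,b_+]$ put
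$$\omega_U=\sqrt{1-b^2\eta^2},\qquad\omega_V=\sqrt{1-\eta^2},\qquad\Omega=\omega_U+\omega_V .$$
We look for solutions of the form
$$\Psi=A\lambda^{1/2}e^{\theta\sigma_1/2}e^{-i\omega_U\tau}\binom{w_1}{iw_2}(y,\Omega\tau+\varphi_0),\qquad w(y,\varphi)=\sum_{n\in\mathbb Z}\binom{p_n}{q_n}e^{-in\varphi},\tag{6}$$
with $p_n(y),q_n(y)$ real and $\varphi_0$ arbitrary. We write $\|w\|$ for the $H^1$ norm in the angle $\varphi$. Since $\partial_t\pm\partial_x=e^{\mp\theta}(\rho^{-1}\partial_\theta\pm\partial_\rho)$, Eq. (1) becomes
$$\binom{p_n}{q_n}'=\frac1\eta\binom{(1+\lambda\nu_n)q_n}{(1-\lambda\nu_n)p_n}-\frac\eta2\sigma_1N_n,\qquad\nu_n=\omega_U+n\Omega .\tag{7}$$
The prime is $d/dy$, and $N_n$ are the Fourier coefficients of
$$N=\lambda^\kappa\big||w_1|^2-|w_2|^2\big|^\kappa w .$$
They are real, and $\|N\|\le C\lambda^\kappa\|w\|^{2\kappa+1}$. The Cauchy theory of Section II applies to Eq. (7), with $y$ as the evolution variable and with continuous dependence on $b$.

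The two fundamental frequencies are $\nu_0=\omega_U$ and $\nu_{-1}=-\omega_V$. Let $w_\perp$ be the sum of all other harmonics, and let $\mathcal U(y,y')$ be its linear propagator.

For $\lambda\ge3/4$ these harmonics have $|\lambda\nu_n|\ge2$. Under the linear flow, the derivative of $p_n^2+q_n^2-(p_n^2-q_n^2)/(\lambda\nu_n)$ is $-(p_n^2-q_n^2)\,(1/(\lambda\nu_n))'$. Since $1/(\lambda\nu_n)$ has variation at most $1/2$, the propagator $\mathcal U$ is uniformly bounded in this region. For $\lambda\le3/4$ its growth rate is at most $1/\eta$.

For the fundamental modes $P=U,V$ we put $E_P=\lambda\omega_P$ and $k_P^2=(1-E_P^2)/\eta^2$, and define
$$U=p_0,\quad U_1=\frac{1+E_U}\eta\,q_0,\qquad V=q_{-1},\quad V_1=\frac{1+E_V}\eta\,p_{-1}.$$
Let $N_P$ be the corresponding coefficient $N_0$ or $N_{-1}$, and let $n_P$ be its component along $P$. Dropping the index on $E$ and $k$, we have
$$P'=P_1+O(\eta|N_P|),\qquad P_1'=k^2P+\frac{E'}{1+E}P_1-\frac{1+E}2n_P,\qquad(k^2)'=-\varepsilon\lambda^3\omega_P^2.\tag{8}$$
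Where $k^2>0$, the growing and decaying amplitudes $g=P+P_1/k$ and $d=P-P_1/k$ obey
$$g'=kg+r^+,\quad d'=-kd+r^-,\qquad|r^\pm|\le\frac{C\varepsilon}{k^2}\max(|g|,|d|)+\frac Ck|N_P|.\tag{9}$$

### B. Solutions that decay in front

Fix a small constant $h_0>0$ and let $W(y)=\exp\big(-\frac23\int_y^0k_V\big)$. We show that for any values $|g_U(0)|,|g_V(0)|\le h_0$ there is a solution on $y\le0$ with
$$|g_P|,\ |d_P|,\ \|w_\perp\|\le2h_0W(y).\tag{10}$$
It is the fixed point of
$$g_P(y)=g_P(0)e^{-\int_y^0k_P}-\int_y^0e^{-\int_y^{y'}k_P}r_P^+\,dy',\qquad d_P(y)=\int_{-\infty}^ye^{-\int_{y'}^yk_P}r_P^-\,dy',$$
$$w_\perp(y)=-\frac\eta2\int_{-\infty}^y\mathcal U(y,y')\sigma_1N_\perp\,dy'.$$

On $y\le0$ we have $k_U\ge k_V\ge1$, and Eq. (10) implies $\|w\|\le Ch_0W$. The first two integrals are therefore at most $C(\varepsilon+h_0^{2\kappa})h_0W$.

For $\lambda\le3/4$ we have $1/\eta\le\frac85k_V$, so $\|\mathcal U(y,y')\|\le C\exp(\frac85\int_{y'}^yk_V)$. Since $\|N\|\le Ch_0W^3$, the third integral is at most $C\eta h_0W$.

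The same estimates apply to differences, with $w_\perp$ measured in $L^2$. The map is thus a uniform contraction, and its fixed point depends continuously on $g_U(0)$, $g_V(0)$ and $b$. Note that $W(-L)\le\eta^2$.

### C. Coupled nonlinear Schrödinger equations

We continue the solution to $y>0$. Consider any interval starting at $-L$ and contained in $[-L,2L]$ on which $U,U_1,V,V_1$ are bounded by a constant. Put $f=|U^2-V^2|^\kappa$.

As long as $\|w_\perp\|\le1$, the function $|w_1|^2-|w_2|^2$ differs from the $\varphi$-independent number $U^2-V^2$ by $O(\eta+\|w_\perp\|)$ in $H^1$. Since $\kappa>1$, it follows that
$$\big\|N-f\,(U,Ve^{i\varphi})^T\big\|\le C(\eta+\|w_\perp\|).$$
Gronwall's inequality then gives $\|w_\perp\|\le C\eta^2L$, and Eq. (8) becomes
$$\begin{aligned}U'&=U_1+O(\eta),&U_1'&=(b^2-\varepsilon y-f)U+O(\eta),\\ V'&=V_1+O(\eta),&V_1'&=(1-\varepsilon y-f)V+O(\eta).\end{aligned}\tag{11}$$
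These are stationary NLS equations in a uniform field. Their force balance is
$$H'=\varepsilon(U^2-V^2)+O(\eta),\tag{12}$$
where
$$H=U_1^2-V_1^2-(b^2-\varepsilon y)U^2+(1-\varepsilon y)V^2+\frac{(U^2-V^2)f}{\kappa+1}.$$
A localized solution thus needs $\int U^2\approx\int V^2$.

The NLS soliton is
$$\phi_b(y)=[(\kappa+1)b^2]^{1/(2\kappa)}\operatorname{sech}^{1/\kappa}(\kappa by),\qquad\int\phi_b^2=Mb^{2/\kappa-1},\qquad M=\int\phi_1^2 .$$
By our choice of $b_0$, one $U$ pulse with $b=b_0$ balances two $V$ pulses.

Where all four amplitudes $g_P,d_P$ are at most $2h_0$ in size, each mode separately satisfies $k\ge0.9$ and $|r^\pm|\le\frac1{10}\max(|g|,|d|)+C\eta$. Equation (9) then gives the following *cone property*:

- The set $\mathcal K=\{|g|\ge\max(|d|,\sqrt\eta)\}$ is forward invariant, and $|g|$ increases in it.
- The same holds backward in $y$ with $g$ and $d$ interchanged.
- A mode that stays outside $\mathcal K$ on $[y',y]$ satisfies
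$$|g(y)|,\ |d(y)|\le|d(y')|e^{-(y-y')/2}+\sqrt\eta .\tag{13}$$

## IV. A self-accelerating three-pulse solution

Let $\Lambda=\log(1/\varepsilon)$, $Y=\frac32\Lambda$ and $z=y-Y$. We take
$$g_V(0)=h_0,\qquad g_U(0)=e^{\xi-bY},$$
and shoot with the two parameters $(\xi,b)\in[-\Xi,\Xi]\times[b_-,b_+]$. In Subsection A the constants $c,C,c_0,C_0$ do not depend on $\Xi$.

### A. The three pulses

By the cone property on $[-L,0]$, we have $|d_U(0)|<g_U(0)$, and $|U|\le g_U(0)$ on that interval. Define
$$H_V=V_1^2-(1-\varepsilon y)V^2+\frac{|V|^{2\kappa+2}}{\kappa+1}.$$
Since $|f-|V|^{2\kappa}|\le CU^2$, Eq. (11) gives
$$H_V'=\varepsilon V^2+O(U^2|VV_1|)+O(\eta).\tag{14}$$
Hence $2c_0\varepsilon\le H_V(0)\le M\varepsilon$, where $c_0>0$ depends on $h_0$.

We claim that if $C_0$ is large, $K$ is large in terms of $C_0$ and $\Xi$, and $\varepsilon$ is small, then on $0\le y\le Y-K$
$$U,U_1>0,\qquad|\log g_U-\xi-bz|\le C_0,\qquad c_0\varepsilon\le H_V\le3M\varepsilon .\tag{15}$$
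These bounds hold at $y=0$. We assume them up to some point and show that they hold there with strict inequalities.

We first find the shape of $V$. By Eq. (15), $U\to0$ uniformly on $y\le\frac54\Lambda$. On bounded intervals of $y$, $V$ therefore converges to a translate of $\phi_1$. After this pulse, while $|V|\le h_0$,
$$V_1^2=H_V+V^2\big[1+O(\varepsilon\Lambda+|V|^{2\kappa})\big],\qquad H_V\asymp\varepsilon .$$
So $V$ passes monotonically through zero. Integrating $dV/|V'|$ shows that the passage between $|V|=h_0$ and $|V|=a\ge\sqrt\varepsilon$ takes a length $\log(1/a)+O(1)$. The passage through $|V|\le\sqrt\varepsilon$ takes a length $O(1)$.

Thus $V$ reaches $-h_0$ at $y=\Lambda+O(1)$, follows a translate of $-\phi_1$, and decays again in the same way. Consequently
$$|V|+|V_1|\le Ce^{-\min(y,|y-\Lambda|)},\qquad -V\asymp\sqrt\varepsilon\,e^{-z}\quad\text{for }y\ge\Lambda.\tag{16}$$

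Next we consider $U$. We have $f\le\max(|U|,|V|)^{2\kappa}<3$, whereas $b^2>4$. Equation (11) thus keeps $U$ and $U_1$ positive, so $|d_U|\le g_U$. Then Eq. (9) gives $(\log g_U)'=b+O(\varepsilon\Lambda+f)$. For $K$ large, $\int f\,dy\le C$ independently of $C_0$. This improves the second bound in Eq. (15).

Finally, inserting Eqs. (15) and (16) into Eq. (14) and using $b>2$, we get
$$H_V=\varepsilon\Big[\int_{-L}^yV^2+O\big(e^{2(C_0+\Xi+z)}\big)+o(1)\Big].\tag{17}$$
The integral is at most $2M+o(1)$, and it tends to $2M$ at fixed $z$. This improves the last bound and proves Eq. (15).

Now take any sequence $\varepsilon\to0$, with any choice of parameters. By Eq. (11) and continuous dependence, along a subsequence $(\xi,b)$ converges and
$$U\to\phi_b(z-z_0),\qquad V/\sqrt\varepsilon\to\mathcal V(z),\qquad|bz_0+\xi|\le C .\tag{18}$$
The convergence is locally uniform in $z\in\mathbb R$, and $U_1$ and $V_1/\sqrt\varepsilon$ converge to the derivatives. The function $\mathcal V$ solves
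$$\mathcal V''=\big[1-\phi_b^{2\kappa}(z-z_0)\big]\mathcal V.\tag{19}$$
The potential decays at the rate $2\kappa b>2$, so $\mathcal V=-De^{-z}+Ge^z+o(e^z)$ as $z\to-\infty$. Equation (16) gives $D\asymp1$, and Eq. (17) gives $4DG=2M$.

Equation (19) is of Pöschl–Teller type. Put $\ell=1/\kappa$ and $\mu=\ell/b$, so that $0<\mu<\ell<1$. For $z_0=0$, the solution that decays at $+\infty$ is
$$Z(z)=e^{-z}\,{}_2F_1\Big(-\ell,\ell+1;1+\mu;\frac1{1+e^{2\kappa bz}}\Big).$$
The connection formula for ${}_2F_1$ [18] gives $Z=\mathsf Ae^{-z}+\mathsf Be^z+o(e^z)$ as $z\to-\infty$, with
$$\mathsf A=\frac{\Gamma(1+\mu)\Gamma(\mu)}{\Gamma(1+\mu+\ell)\Gamma(\mu-\ell)}<0,\qquad\mathsf B=\frac{\sin\pi\ell}{\sin\pi\mu}>0 .\tag{20}$$
Evaluating the Wronskian of $Z(z-z_0)$ and $\mathcal V$ at both ends, we find that as $z\to+\infty$
$$\mathcal V=Je^{z-z_0}+O(e^{-z}),\qquad J=\mathsf AGe^{z_0}+\mathsf BDe^{-z_0}.\tag{21}$$
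We now fix $\Xi$ so large that $J>0$ whenever $\xi=\Xi$, and $J<0$ whenever $\xi=-\Xi$.

### B. The region behind the pulses

Fix $z_1$ so that every limit in Eq. (18) satisfies $2\phi_b(z-z_0)\le\frac14h_0e^{-(z-z_1)/2}$ for $z\ge z_1$. Put
$$y_1=Y+z_1,\qquad h(y)=\max\big(h_0e^{-(y-y_1)/2},\ \eta^2/\varepsilon\big).$$
At $y_1$ all four amplitudes are smaller than $h/2$. For $y\ge2L$ we have $h=\eta^2/\varepsilon$.

Each fundamental mode has a turning point, where $k_P=0$. Define $y_P$, just before it, by $k_P(y_P)=k_*:=K_0\varepsilon^{1/3}$, where $K_0$ is a large constant. Then $y_V\approx1/\varepsilon$ and $y_U\approx b^2/\varepsilon$.

We say that the solution *exits* at the first $y\ge y_1$ where $|g_P|=h$ for a mode with $y\le y_P$. Fix any $\lambda_*>2$, and write $C_*$ for constants depending on it. We claim that up to the exit, or up to $\lambda=\lambda_*$ if there is no exit,
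$$|d_P|\le\tfrac12h\ \ (y\le y_P),\qquad\|w\|\le Ch\ \ (y\le2L),\qquad\|w\|\le C_*\eta^2/\varepsilon\ \ (y\ge2L).\tag{22}$$
We also claim that every exit is transversal.

On $y_1\le y\le2L$, Section III C gives $\|w_\perp\|\le C\eta^2L\le h$. Hence $\|w\|\le Ch$ and $|r^\pm|\le C(\varepsilon+h_0^{2\kappa})h\le kh/10$. Where $|d|=h/2$ we get $|d|'\le-0.4kh<h'/2$, so this level is never crossed. Where $|g|=h$ we get $|g|'>0$, while $h$ is nonincreasing.

On $y\ge2L$ we assume provisionally that $\|w\|\le\eta^{3/2}$. The remaining interval has length at most $2/(\varepsilon\eta^2)$, so
$$\|N\|\le C_*\eta^{9/2},\qquad\int\|N\|\,dy\le C_*\eta^{5/2}/\varepsilon .\tag{23}$$
This keeps $\|w_\perp\|\le h$. For $y\le y_P$ we have $\varepsilon/k^3\le K_0^{-3}$. So again $|r^\pm|\le kh/10$, and the previous argument applies.

For $y\ge y_P$ we use
$$\mathcal E=P^2+P_1^2/\varpi,\qquad\varpi=\max(k_*^2,-k^2).$$
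The function $\varpi$ is nondecreasing, and $\mathcal E(y_P)\le h^2$. Equation (8) gives
$$\mathcal E'\le\Big(2k_*\mathbf 1_{\{|k^2|\le k_*^2\}}+\frac{2E'}{1+E}\Big)\mathcal E+\frac{C_*}{k_*}\|N\|\sqrt{\mathcal E}.$$
The set $|k^2|\le k_*^2$ has length at most $3k_*^2/\varepsilon$, so the bracket has integral at most $6K_0^3+C_*$. With Eq. (23) we obtain $\sqrt{\mathcal E}\le C_*h$.

Since $\eta^2\varpi\le\lambda_*^2$, both components of the harmonic are at most $C_*h$. Thus $\|w\|\le C_*\eta^2/\varepsilon\ll\eta^{3/2}$. This removes the provisional assumption and proves Eq. (22).

### C. Choice of the parameters

Let $G_P(\xi,b)\in[-1,1]$ be the value of $g_P/h$ at the exit or at $y_P$, whichever comes first. By transversality, $G_V$ is continuous. The function $G_U$ can be discontinuous only when $V$ exits exactly at $y_V$, and then $|G_V|=1$. Hence $(1-|G_V|)G_U$ is continuous.

Suppose the $V$ mode enters $\mathcal K$ in $[y_1,2L]$, before any exit. Since $h(2L)<\sqrt\eta$, the solution must exit before $2L$. Then $G_V$ is nonzero and has the sign of $g_V$ at entry.

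We now determine signs on the sides of the parameter rectangle. It suffices to do so along the subsequences of Eq. (18).

*The sides $\xi=\pm\Xi$.* By the choice of $z_1$, there is no exit on any fixed bounded interval of $z$ when $\varepsilon$ is small. By Eq. (21), the $V$ mode lies in $\mathcal K$ at a large fixed $z$, and $g_V$ has the sign of $J$. Hence $\pm G_V>0$.

*The sides $b=b_\pm$, at points where $G_V=0$.* Here the $V$ mode stays outside $\mathcal K$ until the exit or until $2L$. On that range, Eq. (13) gives $V^2+V_1^2\le C\varepsilon e^{-z}+C\eta$. We integrate Eq. (12) from $-L$ and use Eqs. (15)–(18) and (22). For $z\ge z_2\ge z_1$ in the same range, the result is
$$H_U:=U_1^2-(b^2-\varepsilon y)U^2+\frac{|U|^{2\kappa+2}}{\kappa+1}=\varepsilon\big[M(b^{2/\kappa-1}-2)+O(e^{-z_2})+o(1)\big].$$
We fix $z_2$ large, so that $\pm H_U\ge c\varepsilon$. This is incompatible with Eq. (22) at $y=2L$. The solution therefore exits earlier, and it does so through $g_U$. At the exit $|d_U|<|g_U|$, so $U$, $U_1$ and $g_U$ have the same sign.

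At $z=z_2$ we have $U>0>U_1$. If $H_U>0$, then $U_1$ cannot vanish while $U$ is small, so $G_U=-1$. If $H_U<0$, then $U$ cannot vanish, so $G_U=1$. Thus $G_U=\mp1$ at these points.

By compactness, if the number $\mathcal C$ is large enough (depending on $\varepsilon$), the continuous function
$$\tilde G=(1-|G_V|)G_U-\mathcal C\,(b-b_0)|G_V|$$
is negative on $b=b_+$ and positive on $b=b_-$. Each of $G_V$ and $\tilde G$ now has opposite signs on its own pair of opposite sides. By the Poincaré–Miranda theorem they have a common zero. At this zero $G_U=G_V=0$, so there is no exit.

We have obtained an exact solution of Eq. (7) on the whole region $0<\lambda\le\lambda_*$. It is bounded, it satisfies Eq. (18) along a sequence $\varepsilon\to0$, and
$$\int_{-\infty}^{2L}\|w\|^2dy\le C,\qquad\|w\|\le C_*\eta^2/\varepsilon\quad(y\ge2L),\tag{24}$$
with $C$ independent of $\lambda_*$.

## V. Instability results

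### A. $1<\kappa<2$

Fix a large rapidity $\Theta$ and put
$$\lambda_*=e^{\Theta+2},\quad\rho_*=\rho_0/\lambda_*,\quad T=\rho_0\sinh\Theta,\quad\mathcal N=A\eta^{-1/2},\quad\varrho=A\rho_0^{1/2}\eta^2/\varepsilon .$$
The numbers $\mathcal N$ and $\varrho$ measure the pulses and the radiation, respectively. As $\varepsilon\to0$,
$$\mathcal N\asymp\eta^{1/\kappa-1/2}\to0,\qquad\varrho/\mathcal N\to0,\qquad T\varrho^{2\kappa}\le C_*\eta^{\kappa-1}\varepsilon^{-1-3\kappa}\to0 .\tag{25}$$
The first limit uses $\kappa<2$, and the last uses $\kappa>1$.

*The initial datum.* Equation (6) defines a continuous solution on $\{t\ge0,\ x-t\ge\rho_*\}$, which is bounded for $t\le T$. By Eq. (7),
$$\eta|\partial_yw|\le C(1+\lambda)(|w|+|\partial_\varphi w|).$$
Averaging over $\varphi_0$ and using Eq. (24), we can choose $\varphi_0$ so that $\Psi(0)$ has $H^1$ norm at most $C\mathcal N$ on $y\le2L$, and at most $C_*\varrho$ on $y\ge2L$. We extend it to $x<\rho_*$ with $H^1$ norm at most $C_*\varrho$. For small $\varepsilon$,
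$$\|\Psi(0)\|_{H^1}\le C\mathcal N,\tag{26}$$
with $C$ independent of $\Theta$. The solution with this datum agrees with Eq. (6) on $x-t\ge\rho_*$.

*Existence up to time $T$.* On the strip $\Sigma=\{0\le t\le T,\ \rho_*\le x-t\le2\rho_*\}$ we have $\rho^2\le4\rho_*(T+\rho_*)<\rho_0^2/2$ and $\theta\le C_*$. Equation (24) therefore gives
$$|\Psi|\le C_*\varrho\ \text{ on }\Sigma,\qquad\|\Psi\|_{H^1(\Sigma)}\le C_*\varrho\,\rho_0^{1/2}.$$
Let $\chi$ be a smooth function of $(x-t)/\rho_*$, equal to 1 to the left of $\Sigma$ and to 0 to its right. The equation for $\chi\Psi$ has the source $(\chi_t+\sigma_1\chi_x)\Psi$. Its norm in $L^1_tH^1_x$ is at most $C_*\rho_0^{-1}T^{1/2}\varrho\rho_0^{1/2}\le C_*\varrho$.

The free evolution is unitary on $H^1$. Hence $e(t)=\|\chi\Psi(t)\|_{H^1}+\varrho$ satisfies
$$e(t)\le C_*\varrho+C_*\int_0^te^{2\kappa+1}dt'.$$
By Eq. (25), $e\le C_*\varrho$ up to time $T$. The solution thus stays bounded on the whole line and exists on $[0,T]$.

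*Growth.* At $t=T$, consider the interval of $x$ on which $|z-z_0|\le1$. There $\lambda\to1$, $\theta\to\Theta$ and $x-t>\rho_*$. By Eqs. (6) and (18),
$$\Psi=A\,e^{-i\omega_U\tau}\big[\phi_b(z-z_0)\,e^{\Theta\sigma_1/2}(1,0)^T+o(1)\big].$$
Moreover $\partial_x\tau\to-\sinh\Theta$ and $\eta^{-1}\partial_xy\to-\cosh\Theta$.

A shift of $x$ by $l=\pi/\sinh\Theta$ therefore reverses the sign of the leading term. Since $|e^{\Theta\sigma_1/2}(1,0)^T|^2=\cosh\Theta$,
$$\|\Psi(\cdot+l,T)-\Psi(\cdot,T)\|_{L^2}^2\ge4\mathcal N^2\Big[\int_{-1}^1\phi_b^2+o(1)\Big].$$
Equations (5) and (26) give
$$\|\Psi(T)\|_{H^s}\ge c\,(\sinh\Theta)^s\,\|\Psi(0)\|_{H^1},\tag{27}$$
with $c$ independent of $\Theta$.

Take $a=\delta/(2\|\Psi(0)\|_{H^1})$, which exceeds 1 by Eq. (25). By Eq. (4), one of the solutions $B_a\Psi$ and $B_a(i\Psi)$ has initial $H^1$ norm at most $\delta/2$ and final $H^s$ norm at least $c\delta(\sinh\Theta)^s$. We choose $\Theta$ so that this exceeds $R$.

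*Superposition.* Let $\psi$ be $\psi_\omega$, or any $H^1$ datum with a global solution. Approximate $\psi$ and the datum just constructed, in $H^1$, by smooth functions of compact support. If the approximations are close enough, both solutions exist on $[0,T]$, and the second still has final $H^s$ norm above $R$.

Translate the second solution far to the right. The supports then remain disjoint on $[0,T]$, so the sum is a solution. As the translation grows, its squared $H^s$ norm at time $T$ tends to the sum of the two squared norms. This proves Eq. (3), with the first inequality in $H^1$.

Finally, let $\mathcal O_R$ be the set of $H^1$ data whose solution has $H^1$ norm above $R$ at some time. It is open by lower semicontinuity. It contains all data with finite lifespan, and we have just shown that its closure contains all other data. By Baire's theorem, $\bigcap_{R\in\mathbb N}\mathcal O_R$ is a dense $G_\delta$ set. This completes part (a).

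### B. $0<\kappa<1$

Let $x_0$ be large, put $\zeta=e^{-\beta x_0}$, and define
$$a(x)=1+\zeta^{-(1+\kappa)/2}\operatorname{sech}2\beta(x-x_0),\qquad\Psi^0(x,0)=B_{a(x)}\psi_\omega(x).$$
This datum has $S=S_\omega>0$, and
$$\|\Psi^0(0)-\psi_\omega\|_{H^1}\le C\zeta^{(1-\kappa)/2}\to0\qquad(x_0\to\infty).\tag{28}$$

We first show that its solution exists for a time independent of $x_0$. For any $x_1$, the function $S_\omega(x_1)^{-1/2}B_{1/a(x_1)}\Psi^0$ solves Eq. (2) with the bounded coupling $S_\omega(x_1)^\kappa$. Since $|a'|\le2\beta a$, its datum on $|x-x_1|\le1$ is bounded in $C^1$ and has $S\ge c$, uniformly in $x_0$ and $x_1$.

The nonlinearity is smooth where $S>0$. The method of characteristics thus gives a uniform $t_0\in(0,\frac14]$ and a smooth solution on $\mathbb R\times[0,t_0]$ with
$$S\asymp S_\omega,\qquad|\Psi^0|+|\partial_x\Psi^0|\le Ca|\psi_\omega| .$$
In particular, $\Psi^0$ is bounded in $C([0,t_0];H^1)$ uniformly in $x_0$.

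Put $a_0=a(x_0)$ and $\Phi=B_{1/a_0}\Psi^0$. Initially $\mathrm{Im}\,\Phi_-=-a(x)v(x)/(\sqrt2\,a_0)$. After decreasing $t_0$, the uniform $C^1$ bound gives
$$|\Phi|\le C\zeta,\qquad S\asymp\zeta^2,\qquad|\mathrm{Im}\,\Phi_-|\ge c\zeta\qquad(|x-x_0|\le1,\ t\le t_0).\tag{29}$$

Fix $T\in(0,t_0]$, and let $\chi\ge0$ be a fixed bump function translated to have support in $|x-x_0|<\frac14$. We add $i\gamma\chi\cos nx$ to $\Phi_+(x,0)$, where $\gamma=\delta'a_0n^{-s}$ and $\delta'>0$. Let $\alpha$ solve the transport equation of geometrical optics,
$$(\partial_t+\partial_x)\alpha=2i\kappa S^{\kappa-1}\,\mathrm{Re}(\alpha^*\Phi_-)\,\Phi_-,\qquad\alpha(x,0)=i\chi(x).\tag{30}$$
In the components $\pm$, write the perturbed solution as $\Phi+\gamma[(\alpha\cos n(x-t),0)+\mathcal R]$.

The remainder $\mathcal R$ vanishes initially and is supported in $|x-x_0|\le1$. It solves the linearization of Eq. (2) with two sources. One is $O(\gamma(1+|\mathcal R|^2))$. The other occurs only in the equation for $\mathcal R_-$, and is a smooth function times $\cos n(x-t)$. Its integral along the characteristics $x+t=\text{const}$ is $O(1/n)$, by integration by parts.

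Gronwall's inequality gives $\mathcal R=O(\gamma+1/n)$ uniformly, as $n\to\infty$ with $x_0$ fixed. The perturbed solution therefore exists on $[0,T]$, is smooth, and has $S>0$. The nonlinearity is locally Lipschitz near its values, so it is the only continuous solution with its datum.

By Eq. (29), the coefficients in Eq. (30) are $O(\zeta^{2\kappa})$. One iteration yields
$$\mathrm{Re}\,\alpha(x+T,T)=-\chi(x)\Big[2\kappa\int_0^T\big(S^{\kappa-1}(\mathrm{Im}\,\Phi_-)^2\big)(x+t,t)\,dt+O(\zeta^{4\kappa})\Big]\le-cT\zeta^{2\kappa}\chi(x).$$

Now apply $B_{a_0}$ to the perturbed solution and call the result $\Psi$. Initially $\Psi_+-\Psi_+^0=i\delta'n^{-s}\chi\cos nx$ and $\Psi_-=\Psi^0_-$, so $\|\Psi(0)-\Psi^0(0)\|_{H^s}\le C\delta'$. At time $T$,
$$\mathrm{Re}(\Psi_+-\Psi_+^0)=\delta'a_0^2n^{-s}\big[\mathrm{Re}\,\alpha\,\cos n(x-T)+o(1)\big].$$
Equation (5) with $l=\pi/n$ gives, for large $n$,
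$$\|\Psi(T)-\Psi^0(T)\|_{H^s}\ge c\,\delta'Ta_0^2\zeta^{2\kappa}\ge c\,\delta'T\zeta^{\kappa-1}.\tag{31}$$
We choose first $\delta'$ small, then $x_0$ large, and then $n$ large. Equations (28) and (31) prove Eq. (3) and part (b).

### C. Discussion

The instability occurs away from the core of the wave. For $1<\kappa<2$ it comes from a wide, distant packet, and for $0<\kappa<1$ from the far tail. The theorem does not say that the core is destroyed. It is thus compatible with spectral stability [7], and with the simulations of [3], which followed the centroid in a finite box. It does show that the stable intervals of [3] for non-integer $\kappa<2$ are not intervals of orbital stability in $H^s$. Stability in $L^2$, or under suitably weighted smallness assumptions, remains open.

The bound $\kappa<2$ in part (a) is sharp. For integer $\kappa\ge2$, small $H^1$ data have solutions that remain small in $L^\infty_tH^1_x\cap L^4_tL^\infty_x$ [19, Sec. 4]. That proof uses only the $H^1$ bound on the nonlinearity stated in Section II, so it applies to every real $\kappa\ge2$.

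We make no claim for $\kappa=1$. In that case the coefficient $\mathsf B$ in Eq. (20) vanishes, because the cubic soliton is reflectionless, and the factor $\zeta^{\kappa-1}$ in Eq. (31) equals 1.

For $0<\kappa<1$ our solutions have $S>0$, so the result does not depend on how the power is defined for $S<0$. For $1<\kappa<2$ the choice $|S|^\kappa$ matters, since it allows pulses of negative energy to bind themselves. The choice $S|S|^{\kappa-1}$ is not covered in that range.

## VI. Summary

We have shown that for $0<\kappa<2$, $\kappa\neq1$, no solitary wave of Eq. (1) is orbitally stable in $H^s$, $0<s\le1$, whatever its frequency or number of humps.

For $1<\kappa<2$, two pulses of negative energy and one of positive energy form a bound state that accelerates itself to any prescribed rapidity. This state can be arbitrarily small, so the vacuum is unstable and generic solutions are unbounded in $H^1$. For $0<\kappa<1$, a local $SU(1,1)$ deformation of the tail amplifies short waves by an arbitrarily large factor in an arbitrarily short time. Whether the cubic equation has an instability of either kind is an open question.
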